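\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newenvironment{pf}{\par\noindent{\sc Proof}:\ }{\hfill$\Box$\par\medskip}
\newcommand{\J}{\mathfrak{J}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\FIN}{\mathrm{FIN}}

\begin{document}

\title{Reflexive counterexamples to a conjecture of Grothendieck}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Pisier disproved a conjecture of Grothendieck by constructing an infinite dimensional Banach space on whose tensor square the injective and the projective norm are equivalent. We show that such a space can be {\it reflexive}. For each $1<p<2$ we construct a separable, infinite dimensional, reflexive space $X_p$ such that $X_p$ and its dual have cotype 2 and satisfy Grothendieck's theorem, and such that $X_p\tilde\otimes_\varepsilon X_r=X_p\tilde\otimes_\pi X_r$ for all $p$ and $r$. In particular, {\it every} bounded operator from $X_p$ to $X_r'$ is nuclear (theorem 5.1). The spaces are pairwise totally incomparable. Our main tool is a lifting theorem for vector valued functions of bounded variation on weighted trees (theorem 3.1). Finally we prove that a maximal Banach ideal satisfies the principle of local reflexivity if and only if it is right-accessible, which answers two questions of Oertel (theorem 6.1).\\

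\noindent{\it Key words and phrases:} accessibility, cotype 2, Grothendieck's theorem, nuclear operators, Pisier spaces, reflexivity, tensor norms\\

\noindent{\it 2020 Mathematics Subject Classification:} primary 46B28, 46M05; secondary 46B10, 47B10, 47L20.
\end{abstract}

\section{Introduction}

Grothendieck conjectured that the injective norm $\varepsilon$ and the projective norm $\pi$ can be equivalent on $E\otimes F$ only if one of the Banach spaces $E$, $F$ is finite dimensional (cf.\ \cite{gr}). In 1983 Pisier \cite{pi83} constructed an infinite dimensional space $P$ with $P\tilde\otimes_\varepsilon P=P\tilde\otimes_\pi P$. Both $P$ and $P'$ have cotype 2, and both are {\it GT spaces}: all their operators into Hilbert space are absolutely summing. Further counterexamples rest on this one. John \cite{jo} showed that every compact operator from $P$ to $P'$ is nuclear. Pisier used $P$ to obtain a non-accessible maximal Banach ideal (\cite{df}, 31.6), the starting point of Oertel's paper \cite{oe96}.

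How regular can such a space be? It cannot be superreflexive, since it would then contain uniformly complemented copies of the spaces $\ell_2^n$ (see \cite{pi82}). Bourgain and Pisier \cite{bp} refined the method so as to produce spaces with the Radon--Nikod\'ym property, but these constructions are limits of $\ell_1$-amalgamations and do not give reflexivity. To our knowledge the reflexive case of Grothendieck's conjecture has remained open. We also know of no earlier infinite dimensional reflexive GT space, or even reflexive Hilbert--Schmidt space in the sense of Jarchow \cite{ja}. This paper settles these questions:

\begin{quote}
{\it There is a separable, infinite dimensional, reflexive Banach space $X$ such that $X$ and $X'$ are GT spaces of cotype 2, $X\tilde\otimes_\varepsilon X=X\tilde\otimes_\pi X$, and every bounded operator from $X$ to $X'$ is nuclear.}
\end{quote}

Our space is the kernel of an operator $Q-\eta A$. Here $Q$ takes Rademacher coefficients, $A$ is a triangular operator which lists operators into Hilbert space, and $\eta$ is small. This is a dual form of Pisier's scheme, and it also resembles the construction of Bourgain and Delbaen \cite{bd}. Two new ingredients allow us to carry it out inside a reflexive space. First, a weighted variant of the James tree norm \cite{jam} gives reflexive spaces and nevertheless preserves quotient maps, as $\ell_\infty$-sums do (section 3). Second, although a tree can only list operators of bounded variation, a relation between the two exponents in the norm forces all relevant operators to be of this kind (section 4). The passage from the resulting extension property to tensor products follows Pisier (section 5). Section 6 deals with accessibility.

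Notation is as in \cite{df} and \cite{oe96}. Scalars are real; complex examples are obtained by complexification. FIN is the class of finite dimensional spaces, $\FIN(F)$ is the set of finite dimensional subspaces of $F$, $J_M^F$ is the inclusion of a subspace $M$ into $F$, and $j_F$ is the canonical map into $F''$.

\section{On summing operators, cotype and Ka\v sin subspaces}

We collect the known results on which the construction depends. We write $({\cal P}_r,{\bf P}_r)$, $({\cal L}_2,{\bf L}_2)$, $({\cal I},{\bf I})$ and $({\cal N},{\bf N})$ for the absolutely $r$-summing, the Hilbertian, the integral and the nuclear operators. Between Hilbert spaces, ${\bf P}_2$ is the Hilbert--Schmidt norm and ${\bf N}$ is the trace class norm. A 2-summing operator extends to every larger domain with the same ${\bf P}_2$-norm, and ${\bf P}_2(id_M)=\sqrt{\dim M}$ (see \cite{djt}, chapter 4).

Let $(r_i)$ be the coordinate functions on $\{-1,1\}^{\mathbb N}$, equipped with its Haar measure $ds$, and let $(g_i)$ be independent standard Gaussian variables. For $u\in{\cal L}(\ell_2^m,E)$ put $\ell(u):=\E\|\sum g_iue_i\|$. If $B\in{\cal L}(\ell_2^k,\ell_2^m)$, then
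\begin{equation}\label{gauss}
\ell(uB)\le\|B\|\,\ell(u),\qquad \ell(uB)\le\|u\|\,{\bf P}_2(B),\qquad \int\Big\|\sum r_i(s)ue_i\Big\|ds\le2\ell(u).
\end{equation}
The space $E$ has {\it cotype 2} if and only if $(\sum\|ue_i\|^2)^{1/2}\le c\,\ell(u)$ with a constant $c$ independent of $m$ and $u$ (see \cite{djt}, chapter 12). We need three deeper facts.

\begin{itemize}
\item[(F1)] (Pisier; \cite{pi86}, theorem 4.1.) If $E'$ and $F$ have cotype 2, there is a constant $c$ such that ${\bf L}_2(T)\le c\|T\|$ for all finite rank operators $T:E\to F$.
\item[(F2)] (Maurey; \cite{djt}, 11.16.) If $E$ has cotype 2, then ${\cal P}_2(E,F)={\cal P}_1(E,F)$ for every $F$.
\item[(F3)] (Ka\v sin's decomposition; \cite{pi86}, chapter 7.) There is a constant $K\ge2$ with the following property. For every $n$, the space $L_2$ over $3n$ points of equal probability is an orthogonal sum $G_0\oplus G_1\oplus G_2$ of $n$-dimensional subspaces such that $\|h\|_2\le K\|h\|_1$ on $G_0+G_1$ and on $G_0+G_2$.
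\end{itemize}

We fix this $K$. Throughout, $\Omega$ is a finite probability space without null points, and $\E$ also denotes expectation on $\Omega$. A subspace $G\subseteq L_2(\Omega)$ is called a {\it Ka\v sin subspace} if $\|h\|_2\le K\|h\|_1$ for all $h\in G$. It always carries the $L_2$-norm. By Khintchine's inequality, the span of $r_1,\dots,r_m$ in $L_2(\{-1,1\}^m)$ is an example. By the Hahn--Banach theorem, for each functional $\varphi$ on a Ka\v sin subspace $G$ there is a function $f$ on $\Omega$ with
\begin{equation}\label{hb}
\varphi(h)=\E(hf)\quad(h\in G),\qquad\|f\|_\infty\le K\|\varphi\|.
\end{equation}

\section{Lifting along weighted trees}

Fix $1<p<2$, let $p'$ be the conjugate exponent, and define $q$, $a$ and $b$ by
\[
a=\frac1q=\frac1p-\frac12,\qquad b=\frac1{p'}.
\]
Then $q>2$, $p'>2$ and $a+b=\frac12$. We also fix an integer $N$ with $N^b\ge4$ and put $C_0:=32N$. An {\it interval} is a finite interval of positive integers.

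A {\it segment} of a rooted tree is a finite non-empty set of consecutive nodes of a branch. For a family $(\psi_\nu)$ of vectors or numbers indexed by the nodes, we write $\psi(S):=\sum_{\nu\in S}\psi_\nu$. A {\it weighted tree} is a rooted tree $\T$ with finite non-empty levels $\T_1=\{\mbox{root}\},\T_2,\dots$, together with rational numbers $\tau_\nu>0$ $(\nu\in\T)$. The levels met by a segment $S$ form an interval $I(S)$.

A {\it filtered space} is a normed space $V$ given as the union of finite dimensional subspaces $V_1\subseteq V_2\subseteq\cdots$. Let $\J(V)$ be the space of all families $\psi=(\psi_\nu)_{\nu\in\T}$ such that $\psi_\nu\in V_n$ for $\nu\in\T_n$ and
\begin{equation}\label{norm}
\|\psi\|:=\sup\bigg(\sum_{i}\Big(\frac{\|\psi(S_i)\|}{\tau(S_i)^b}\Big)^q\bigg)^{1/q}<\infty.
\end{equation}
The supremum runs over all finite systems of segments whose intervals $I(S_i)$ are pairwise disjoint. The coordinate maps are continuous and the norm is lower semicontinuous for coordinatewise convergence, so $\J(V)$ is complete.

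For an interval $I$, let $P_I$ be the projection which annihilates all levels outside $I$. If $S^I$ is the part of $S$ with levels in $I$, then $(P_I\psi)(S)=\psi(S^I)$ and $\tau(S^I)\le\tau(S)$. Hence $\|P_I\psi\|$ is the supremum (\ref{norm}) restricted to segments with levels in $I$. In particular, it does not depend on the part of the tree beyond $I$, and
\begin{equation}\label{seg}
\|P_I\|\le1,\qquad\|\psi(S)\|\le\tau(S)^b\,\|P_{I(S)}\psi\|.
\end{equation}

\begin{lemma}
Let $I_1,\dots,I_k$ be disjoint intervals, $\psi\in\J(V)$ and $z'\in\J(V)'$. Then
\begin{itemize}
\item[(i)] $\sum_j\|P_{I_j}\psi\|^q\le\|\psi\|^q$,
\item[(ii)] $\|\sum_jP_{I_j}\psi\|^p\le\sum_j\|P_{I_j}\psi\|^p$,
\item[(iii)] $\sum_j\|z'P_{I_j}\|^{p'}\le\|z'\|^{p'}$.
\end{itemize}
Moreover, $P_{[1,n]}\psi\to\psi$, and $\J(V)$ is separable and reflexive.
\end{lemma}

\begin{pf}
Statement (i) follows from the description of $\|P_I\psi\|$. For (ii), let $(S_i)$ be a system as in (\ref{norm}). Put $c_{ij}:=\|\psi(S_i^{I_j})\|/\tau(S_i^{I_j})^b$, with $c_{ij}:=0$ if $S_i^{I_j}$ is empty. Since $bp'=1$, H\"older's inequality gives
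\[
\Big\|\sum_j\psi(S_i^{I_j})\Big\|\le\tau(S_i)^b\Big(\sum_jc_{ij}^p\Big)^{1/p}.
\]
Since $q\ge p$, Minkowski's inequality gives
\[
\Big(\sum_i\Big(\sum_jc_{ij}^p\Big)^{q/p}\Big)^{p/q}\le\sum_j\Big(\sum_ic_{ij}^q\Big)^{p/q}\le\sum_j\|P_{I_j}\psi\|^p.
\]
This proves (ii), and (iii) follows by duality.

By (i), $\|P_{[n+1,m]}\psi\|^q\le\|P_{[1,m]}\psi\|^q-\|P_{[1,n]}\psi\|^q$. So $(P_{[1,n]}\psi)$ is a Cauchy sequence, and its limit is $\psi$. The levels thus form a finite dimensional decomposition. It is boundedly complete, because a family with bounded initial parts belongs to $\J(V)$, and it is shrinking by (iii). By James' criterion, $\J(V)$ is reflexive.
\end{pf}

A linear map $\rho:V\to W$ between filtered spaces is called {\it $\kappa$-onto} if, for all $n$, $\rho(V_n)\subseteq W_n$ and each $y\in W_n$ has a preimage in $V_n$ of norm at most $\kappa\|y\|$. We want to show that $\J(V)\to\J(W)$ is then onto. Lifting each coordinate separately is not enough, since components in $\ker\rho$ accumulate along segments. They have to be cancelled, and because the tree branches, the choice at a node may only depend on that node and its predecessors. The next lemma does this for equal weights. It cancels at each scale in turn, and the costs of the corrections form a telescoping sum.

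\begin{lemma}
Let $\rho:V\to W$ be $\kappa$-onto. For each node $t$ of a finite rooted tree let an index $n(t)$, a number $\sigma_t\ge0$ and a vector $\xi_t\in W_{n(t)}$ be given, where $n(t)$ is non-decreasing along branches. Suppose that
\[
\|\xi(R)\|\le\sigma(R)^a|R|^b\quad\mbox{for all segments }R.
\]
Then there are $\Gamma_t\in V_{n(t)}$ with $\rho\Gamma_t=\xi_t$ and $\|\Gamma(R)\|\le C_0\kappa\,\sigma(R)^a|R|^b$ for all segments $R$.
\end{lemma}

\begin{pf}
Give the root depth 0. A {\it $k$-segment} is a segment which has at most $N^k$ nodes and starts at a depth divisible by $N^k$. Each node $t$ is the last node of exactly one $k$-segment $R_k(t)$, and $R_k(t)$ is a final part of $R_{k+1}(t)$.

We construct, for $k\ge0$, preimages $\Gamma_t^k\in V_{n(t)}$ of $\xi_t$ and numbers $w_t^k\ge0$ such that
\begin{gather}
\|\Gamma^k(R)\|\le w^k(R)\le4\kappa N^{kb}\sigma(R)^a\quad\mbox{for all $k$-segments }R,\label{l1}\\
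\|\Gamma_t^{k+1}-\Gamma_t^k\|\le2(w_t^k-w_t^{k+1})\quad\mbox{for all }t.\label{l2}
\end{gather}
For $k=0$, choose preimages with $\|\Gamma_t^0\|\le\kappa\|\xi_t\|$ and put $w_t^0:=\|\Gamma_t^0\|$.

Suppose that stage $k$ is complete. We treat the nodes in the order of their depth. Given $t$, write
\[
R:=R_{k+1}(t),\qquad S:=R_k(t),\qquad c:=\kappa N^{(k+1)b}\sigma(R)^a.
\]
By (\ref{l1}) and $N^b\ge4$ we have $w_t^k\le w^k(S)\le c$. At each node we shall secure (\ref{l2}) and
\begin{equation}\label{l3}
\|\Gamma^{k+1}(R)-\Gamma^k(S)\|+w^k(S)\le w^{k+1}(R)\le4c.
\end{equation}
Since $\|\Gamma^k(S)\|\le w^k(S)$, this implies (\ref{l1}) for the $(k+1)$-segment $R$.

Put $R^-:=R\setminus\{t\}$, $S^-:=S\setminus\{t\}$ and $B:=\Gamma^{k+1}(R^-)-\Gamma^k(S^-)\in V_{n(t)}$. Then
\begin{equation}\label{l4}
\|B\|+w^k(S^-)\le w^{k+1}(R^-)\le4c.
\end{equation}
Indeed, if $S^-\ne\emptyset$, this follows from (\ref{l3}) at the predecessor of $t$. If $S^-=\emptyset\ne R^-$, it follows from (\ref{l1}) for the $(k+1)$-segment $R^-$. If $R^-=\emptyset$, it is trivial.

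{\it Case 1: $\|B\|\le3c$.} Put $\Gamma_t^{k+1}:=\Gamma_t^k$ and
\[
w_t^{k+1}:=\max\{0,\ \|B\|+w^k(S)-w^{k+1}(R^-)\}.
\]
By (\ref{l4}), $w_t^{k+1}\le w_t^k$, which gives (\ref{l2}). Moreover,
\[
w^{k+1}(R)=\max\{w^{k+1}(R^-),\ \|B\|+w^k(S)\}\le4c,
\]
which gives (\ref{l3}).

{\it Case 2: $\|B\|>3c$.} We have $\rho B=\xi(R\setminus S)$, and $R\setminus S$ is a segment or empty. By the hypothesis there is $L\in V_{n(t)}$ with $\rho L=\rho B$ and $\|L\|\le c$. Put
\[
\theta:=\frac{w_t^k}{\|B\|-c}\in[0,1],\qquad\Gamma_t^{k+1}:=\Gamma_t^k+\theta(L-B),\qquad w_t^{k+1}:=0.
\]
Then $\rho\Gamma_t^{k+1}=\xi_t$, and $\theta\|L-B\|\le\theta(\|B\|+c)\le2w_t^k$, which is (\ref{l2}). Furthermore,
\[
\|\Gamma^{k+1}(R)-\Gamma^k(S)\|=\|(1-\theta)B+\theta L\|\le\|B\|-w_t^k,
\]
so (\ref{l3}) follows from (\ref{l4}). This completes the induction.

Choose $k_0$ such that all segments have at most $N^{k_0}$ nodes, and put $\Gamma:=\Gamma^{k_0}$. For $k\le k_0$, summation of (\ref{l2}) gives $\|\Gamma_t-\Gamma_t^k\|\le2w_t^k$. Hence every $k$-segment $R$ satisfies
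\[
\|\Gamma(R)\|\le3w^k(R)\le12\kappa N^{kb}\sigma(R)^a.
\]
Now let $R$ be any segment, and split its set of depths into maximal $N$-adic intervals. This writes $R$ as a disjoint union of $k$-segments with $N^k\le|R|$, at most $2N$ of them for each $k$. Therefore
\[
\|\Gamma(R)\|\le24N\kappa\,\sigma(R)^a\sum_{N^k\le|R|}N^{kb}\le32N\kappa\,\sigma(R)^a|R|^b,
\]
as claimed.
\end{pf}

Subdividing the nodes, we obtain the lifting theorem for arbitrary weights. Its constant does not depend on the tree.

\begin{theorem}
Let $\T$ be a weighted tree and let $\rho:V\to W$ be $\kappa$-onto. For each $\xi\in\J(W)$ there is $\Gamma\in\J(V)$ with $\rho\Gamma_\nu=\xi_\nu$ for all $\nu$ and $\|\Gamma\|\le C_0\kappa\|\xi\|$. If $\xi$ vanishes on the first $n$ levels, $\Gamma$ can be chosen to vanish there too.
\end{theorem}

\begin{pf}
For $\nu\in\T_n$ put $\sigma_\nu:=\|P_{[1,n]}\xi\|^q-\|P_{[1,n-1]}\xi\|^q$, where $P_\emptyset=0$. By lemma 3.1(i), $\|P_{I(S)}\xi\|^q\le\sigma(S)$. Hence, by (\ref{seg}),
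\begin{equation}\label{clock}
\|\xi(S)\|\le\sigma(S)^a\tau(S)^b\quad\mbox{for all segments }S.
\end{equation}
Also, $\sum_i\sigma(S_i)\le\|\xi\|^q$ for every system $(S_i)$ as in (\ref{norm}).

Fix $m$, and choose $\delta>0$ such that $k_\nu:=\tau_\nu/\delta$ is an integer for all $\nu$ in the first $m$ levels. Replace each such $\nu$ by a chain of $k_\nu$ nodes $t$. For these let $n(t)$ be the level of $\nu$, and put $\xi_t:=\xi_\nu/k_\nu$ and $\sigma_t:=\sigma_\nu/k_\nu$.

Let $R$ be a segment of the new tree, and let $\lambda_\nu$ be the proportion of the chain of $\nu$ which lies in $R$. For $0<y<1$, the set $S_y:=\{\nu:\lambda_\nu>y\}$ is a segment of $\T$ or empty. The quantities $\xi(R)$, $\sigma(R)$ and $\delta|R|$ are the integrals over $y$ of $\xi(S_y)$, $\sigma(S_y)$ and $\tau(S_y)$. The function $(\sigma,\tau)\mapsto\sigma^a\tau^b$ is concave, so (\ref{clock}) implies $\|\xi(R)\|\le\sigma(R)^a(\delta|R|)^b$.

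Apply lemma 3.2 to $(\delta^{-b}\xi_t)$, multiply by $\delta^b$, and sum over each chain. This gives preimages $\Gamma_\nu$ of $\xi_\nu$ on the first $m$ levels with $\|\Gamma(S)\|\le C_0\kappa\,\sigma(S)^a\tau(S)^b$ for all segments in these levels. Extended by zero, they form an element of $\J(V)$ of norm at most $C_0\kappa\|\xi\|$, since $aq=1$. A coordinatewise cluster point for $m\to\infty$ is the required $\Gamma$. For the last assertion, replace $\Gamma$ by $\lim_mP_{[n+1,m]}\Gamma$.
\end{pf}

\section{Reflexive spaces with an extension property}

We now choose the tree, together with integers $d_1\le d_2\le\cdots$. Let $V_n$ be the space of functions on $\{-1,1\}^{\mathbb N}$ which depend only on the first $d_n$ coordinates, with the supremum norm, and let $H_n:=\ell_2^{d_n}\subseteq\ell_2$. From now on $V$ and $H$ are the corresponding filtered spaces, and $Z:=\J(V)$. Let $Z_n\subseteq Z$ consist of the families supported on $\T_n$. The map
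\[
Q:V\to H,\qquad Qf:=\Big(\int r_i(s)f(s)\,ds\Big)_i,
\]
is a contraction and takes $V_n$ into $H_n$.

Each node $\nu$ will carry an operator $A_\nu$. We start with $d_1:=1$, and give the root the weight 1 and the operator 0. Suppose that $\T_1,\dots,\T_n$ and $d_1,\dots,d_n$ have been defined. Then the normed space $Z_1\oplus\dots\oplus Z_n$ is already determined; let $d_{n+1}$ be its dimension. Choose a finite $2^{-n-1}$-net $\Sigma_n$, containing 0, in the unit ball of ${\cal L}(Z_n,H_{n+1})$. Its elements are extended by zero to all other levels. The successors of $\mu\in\T_n$ are all triples $\nu=(\mu,\tau_\nu,A_\nu)$ with
\[
\tau_\nu\in\{j2^{-n}:1\le j\le2^n\},\qquad A_\nu\in\Sigma_n,
\]
such that every segment $S$ ending in $\nu$ satisfies
\begin{equation}\label{adm}
\|A_S\|\le2\tau(S)^b,\qquad\mbox{where }A_S:=\sum_{\nu'\in S}A_{\nu'}.
\end{equation}
Here $A_S$ acts on $Z_1\oplus\dots\oplus Z_n$. The choice $A_\nu=0$ is always allowed, so $\T_{n+1}$ is finite and non-empty. This defines $\T$. As $\|P_{[1,n]}\|\le1$, (\ref{adm}) also holds for $A_S$ as an operator on $Z$.

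Let $Q$ act coordinatewise on $Z$, and put $Az:=(A_\nu z)_{\nu\in\T}$. We set
\[
\kappa_0:=8(1+K)^2,\qquad\eta:=\frac1{4C_0\kappa_0},\qquad\Lambda:=Q-\eta A,
\]
and define
\[
X=X_p:=\{z\in Z:\Lambda z=0\}.
\]

We shall have to solve the equation $\Lambda z=\xi$ with a parameter. For a Ka\v sin subspace $G\subseteq L_2(\Omega)$, let $V^\Omega:=\ell_\infty(\Omega,V)$, and let $V^G$ be the subspace of all $f\in V^\Omega$ with $\E(hf)=0$ for every $h\in G$. Both are filtered by their $V_n$-valued elements. Define $H^\Omega$ and $H^G$ in the same way.

An element $\Phi\in\J(V^\Omega)$ is a function $\Omega\to Z$, and $\|P_I\Phi(\omega)\|\le\|P_I\Phi\|$ for all $\omega$ and $I$. We let $Q$, $A$ and $\Lambda$ act pointwise in $\omega$. If $I^-(S)$ is the interval $I(S)$ shifted down by one (omitting 0), then $A_S=A_SP_{I^-(S)}$, and (\ref{adm}) gives
\[
\|(A\Phi)(S)\|=\max_\omega\|A_S\Phi(\omega)\|\le2\tau(S)^b\|P_{I^-(S)}\Phi\|.
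\]
By lemma 3.1(i), $A:\J(V^\Omega)\to\J(H^\Omega)$ has norm at most 2. Clearly $Q$ is a contraction between these spaces, so $\|\Lambda\|\le2$. All three operators commute with the maps $\Phi\mapsto\E(h\Phi)$, and hence take $\J(V^G)$ into $\J(H^G)$. The case where $\Omega$ is one point shows that $X$ is a closed subspace of $Z$.

The next lemma is a dual form of the theorem of Kisliakov and Pisier on quotients of $L_1$ by Hilbertian subspaces (cf.\ \cite{pi86}, chapter 6). We prove it by the usual truncation.

\begin{lemma}
For every Ka\v sin subspace $G$, the map $Q:V^G\to H^G$ is $\kappa_0$-onto.
\end{lemma}

\begin{pf}
Let $y=(y_i)\in H^G$ be $H_n$-valued, with $\|y\|\le1$. Put $\lambda:=4(1+K)$. For $\omega\in\Omega$ and $s\in\{-1,1\}^{d_n}$ let
\[
f_0(\omega,s):=\sum_ir_i(s)y_i(\omega),\qquad f_1:=f_0\,1_{\{|f_0|>\lambda\}}.
\]
Then $f_0\in V^G$ and $Qf_0=y$. For each $\omega$ we have $\int f_0^4\,ds\le3$, so $\int f_1^2\,ds\le3/\lambda^2$. For fixed $s$, the functional
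\[
\varphi_s(h):=\E\big(h\,(f_0-f_1)(\cdot,s)\big)=-\E\big(h\,f_1(\cdot,s)\big)\qquad(h\in G)
\]
satisfies $\|\varphi_s\|\le\lambda$ and $\|\varphi_s\|^2\le\E f_1(\cdot,s)^2$. Represent it by a function $f_2(\cdot,s)$ as in (\ref{hb}). Then $|f_2|\le K\lambda$, and $\int f_2^2\,ds\le3K^2/\lambda^2$ for each $\omega$. Hence $f:=f_0-f_1-f_2$ is a $V_n$-valued element of $V^G$ with $\|f\|\le(1+K)\lambda=\kappa_0/2$. By Bessel's inequality,
\[
\|y-Qf\|=\|Q(f_1+f_2)\|\le(1+K)\sqrt3/\lambda\le1/2.
\]
Since $y-Qf\in H^G$, we can iterate and sum the resulting geometric series.
\end{pf}

\begin{prop}
For every Ka\v sin subspace $G$ and every $\xi\in\J(H^G)$ there is $\Phi\in\J(V^G)$ with $\Lambda\Phi=\xi$ and $\|\Phi\|\le2C_0\kappa_0\|\xi\|$. The space $X$ is separable, reflexive and infinite dimensional.
\end{prop}

\begin{pf}
By lemma 4.1 and theorem 3.1 there is $\Gamma\in\J(V^G)$ with $Q\Gamma=\xi$ and $\|\Gamma\|\le C_0\kappa_0\|\xi\|$. The error $\xi-\Lambda\Gamma=\eta A\Gamma$ lies in $\J(H^G)$ and has norm at most $\|\xi\|/2$. Iteration gives $\Phi$. If $\xi$ vanishes on the first $n$ levels, then all lifts can be chosen to vanish there, the errors vanish there, and so does $\Phi$.

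Now let $\Omega$ be one point and $G=\{0\}$. Let $z\in Z_n$ be the constant function 1 at one node and zero elsewhere. Then $Qz=0$, so $\Lambda z$ is supported on level $n+1$. Choose $\Phi\in Z$ which vanishes on the first $n$ levels and satisfies $\Lambda\Phi=\Lambda z$. Then $z-\Phi$ is an element of $X$ whose first non-zero level is $n$. As $n$ is arbitrary, $X$ is infinite dimensional. It is separable and reflexive by lemma 3.1.
\end{pf}

For an operator $v$ with values in $Z$ and an operator $T$ defined on $Z$, we introduce the {\it variations}
\[
[v]:=\sup\Big(\sum_j\|P_{I_j}v\|^q\Big)^{1/q},\qquad[T]_*:=\sup\Big(\sum_j\|TP_{I_j}\|^{p'}\Big)^{1/p'},
\]
where the suprema run over all finite systems of disjoint intervals. Operators into $X$ are also regarded as operators into $Z$. We first obtain an extension property in terms of $[v]$.

\begin{prop}
Let $G\subseteq L_2(\Omega)$ be a Ka\v sin subspace and $v\in{\cal L}(G,X)$. Then there is a function $\Phi:\Omega\to X$ with $vh=\E(h\Phi)$ for all $h\in G$ and
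\[
\max_\omega\|\Phi(\omega)\|\le C_0K(1+4C_0\kappa_0)\,[v].
\]
\end{prop}

\begin{pf}
Since $G$ is finite dimensional, $[v]$ is finite by lemma 3.1(i). Let $W$ be the filtered space with $W_n:={\cal L}(G,V_n)$, and define $\rho:V^\Omega\to W$ by $(\rho f)h:=\E(hf)$. For $w\in W_n$, apply (\ref{hb}) to each functional $h\mapsto(wh)(s)$, $s\in\{-1,1\}^{d_n}$. This shows that $\rho$ is $K$-onto.

Put $\xi_\nu h:=(vh)_\nu$. By (\ref{seg}), $\|\xi(S)\|\le\tau(S)^b\|P_{I(S)}v\|$, so $\xi\in\J(W)$ and $\|\xi\|\le[v]$. Theorem 3.1 gives $\Phi_0\in\J(V^\Omega)$ with $\E(h\Phi_0)=vh$ for $h\in G$ and $\|\Phi_0\|\le C_0K[v]$.

Since $v$ takes its values in $X$, we have $\E(h\Lambda\Phi_0)=\Lambda vh=0$, that is, $\Lambda\Phi_0\in\J(H^G)$. By prop.\ 4.1 there is $\Phi_1\in\J(V^G)$ with $\Lambda\Phi_1=\Lambda\Phi_0$ and $\|\Phi_1\|\le4C_0\kappa_0\|\Phi_0\|$. Take $\Phi:=\Phi_0-\Phi_1$.
\end{pf}

It remains to replace $[v]$ by $\|v\|$. Here the choice of the tree enters: its segments approximate all operators into Hilbert space which have bounded variation.

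\begin{lemma}
Let $T\in{\cal L}(Z,\ell_2)$ satisfy $T=TP_{[1,n]}$ and $[T]_*\le1$. Then there are a linear isometry $U:T(Z)\to\ell_2$ and a segment $S$ with $I(S)=[2,n+1]$, $\tau(S)\le2$ and $[UT-A_S]_*\le1/2$.
\end{lemma}

\begin{pf}
The spaces $T(Z_1\oplus\dots\oplus Z_m)$ increase with $m$ and have dimension at most $d_{m+1}$. By orthonormalization there is an isometry $U$ with $UT(Z_m)\subseteq H_{m+1}$ for all $m\le n$. Put
\[
t_m:=[TP_{[1,m]}]_*^{p'}-[TP_{[1,m-1]}]_*^{p'}.
\]
Then $t_m\ge0$ and $\sum t_m\le1$. The definition of the variation also gives $\|TP_{[k,m]}\|^{p'}\le t_k+\dots+t_m$.

Let $\tau_m$ be the least positive multiple of $2^{-m}$ with $\tau_m\ge t_m$. Choose $A_m\in\Sigma_m$ within $2^{-m-1}$ of the restriction of $UT$ to $Z_m$. For $k\le m$ we have $2^{-k}\le\tau_k\le\tau_k^b$, and therefore
\[
\|A_k+\dots+A_m\|\le(t_k+\dots+t_m)^b+2^{-k}\le2(\tau_k+\dots+\tau_m)^b.
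\]
Adding the root to a segment only increases its weight. So, starting with the root $\nu_0$, the triples $\nu_m:=(\nu_{m-1},\tau_m,A_m)$ satisfy (\ref{adm}) and are nodes of $\T$.

Let $S:=\{\nu_1,\dots,\nu_n\}$. Then $\tau(S)\le\sum(t_m+2^{-m})\le2$. The variation satisfies the triangle inequality, and it equals the norm for operators supported on one level. Hence $[UT-A_S]_*\le\sum2^{-m-1}\le1/2$.
\end{pf}

\begin{prop}
Put $C_1:=8/\eta$. For all $u\in{\cal L}(\ell_2^m,X)$ and all $T\in{\cal L}(Z,\ell_2)$ with $[T]_*<\infty$,
\[
{\bf N}(Tu)\le C_1[T]_*\,\ell(u).
\]
\end{prop}

\begin{pf}
Fix $u$ and $n$, and let $\beta$ be the supremum of ${\bf N}(Tu)$ over all $T$ with $T=TP_{[1,n]}$ and $[T]_*\le1$. Such $T$ are contractions, so $\beta$ is finite. Given one of them, choose $U$ and $S$ as in lemma 4.2. By the definition of $X$,
\[
\eta A_Sx=Q(x(S))\quad\mbox{and}\quad\|x(S)\|_\infty\le2\|x\|\qquad(x\in X).
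\]
Choose a contraction $B:H_{n+1}\to\ell_2^m$ with ${\bf N}(A_Su)=\tr(A_SuB)$, and put $x_i:=uBe_i$. By (\ref{gauss}),
\[
\eta\,{\bf N}(A_Su)=\int\sum_ir_i(s)\,x_i(S)(s)\,ds\le2\int\Big\|\sum_ir_i(s)x_i\Big\|ds\le4\ell(u).
\]
Consequently,
\[
{\bf N}(Tu)={\bf N}(UTu)\le{\bf N}(A_Su)+{\bf N}((UT-A_S)u)\le4\ell(u)/\eta+\beta/2.
\]
Thus $\beta\le C_1\ell(u)$. For general $T$, use $[TP_{[1,n]}]_*\le[T]_*$ and let $n\to\infty$.
\end{pf}

The relation $a+b=\frac12$ now turns this lower estimate for Gaussian sums into an upper estimate for the variation.

\begin{lemma}
{\rm(i)} Let $I_1,\dots,I_k$ be disjoint intervals, let $z_j'=z_j'P_{I_j}\in Z'$ have norm at most 1, and let $\lambda_j\ge0$ with $\sum\lambda_j=1$. Then the operator $Tz:=\sum_j\lambda_j^bz_j'(z)e_j$ satisfies $[T]_*\le1$.

{\rm(ii)} Every $u\in{\cal L}(\ell_2^m,X)$ satisfies $[u]\le C_1\|u\|$.
\end{lemma}

\begin{pf}
(i) Let $L$ be an interval. Since $\frac1{p'}+\frac1q=\frac12$, H\"older's inequality and lemma 3.1(i) give
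\[
\|TP_Lz\|\le\Big(\sum_j\lambda_j^{2b}\|z_j'P_L\|^2\|P_{I_j}z\|^2\Big)^{1/2}\le\Big(\sum_j\lambda_j\|z_j'P_L\|^{p'}\Big)^{1/p'}\|z\|.
\]
For disjoint intervals $L_i$, lemma 3.1(iii) therefore yields
\[
\sum_i\|TP_{L_i}\|^{p'}\le\sum_j\lambda_j\sum_i\|z_j'P_{L_i}\|^{p'}\le1.
\]

(ii) Let $I_1,\dots,I_k$ be disjoint and put $\alpha_j:=\|P_{I_j}u\|$. Choose unit vectors $h_j\in\ell_2^m$, and $z_j'$, $\lambda_j$ as in (i), such that
\[
z_j'(uh_j)=\alpha_j\qquad\mbox{and}\qquad\sum_j\lambda_j^{1-a}\alpha_j=\Big(\sum_j\alpha_j^q\Big)^{1/q}.
\]
The second condition can be met because $1-a=1/q'$. Define $T$ as in (i), and $B:\ell_2^k\to\ell_2^m$ by $Be_j:=\lambda_j^{1/2}h_j$. Then ${\bf P}_2(B)=1$. As $1-a=b+\frac12$, prop.\ 4.3 and (\ref{gauss}) give
\[
\Big(\sum_j\alpha_j^q\Big)^{1/q}=\tr(TuB)\le{\bf N}(TuB)\le C_1\ell(uB)\le C_1\|u\|.
\]
Taking the supremum over the intervals proves (ii).
\end{pf}

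Put $C_2:=C_0K(1+4C_0\kappa_0)C_1$, a constant which depends only on $p$. Prop.\ 4.2 and lemma 4.3(ii) together prove:

\begin{theorem}
Let $G\subseteq L_2(\Omega)$ be a Ka\v sin subspace and $v\in{\cal L}(G,X_p)$. Then there is a function $\Phi:\Omega\to X_p$ with $vh=\E(h\Phi)$ for all $h\in G$ and $\max_\omega\|\Phi(\omega)\|\le C_2\|v\|$.\hfill$\Box$
\end{theorem}

\section{On tensor products of reflexive spaces}

We can now prove the main result. The use of two Ka\v sin subspaces in part (b) is Pisier's (cf.\ \cite{pi86}, chapter 10).

\begin{theorem}
The spaces $X_p$ $(1<p<2)$ are separable, reflexive and infinite dimensional. For all $p,r\in(1,2)$ the following statements hold:
\begin{itemize}
\item[(a)] $X_p$ and $X_p'$ are GT spaces of cotype 2.
\item[(b)] The norms $\varepsilon$ and $\pi$ are equivalent on $X_p\otimes X_r$.
\item[(c)] ${\cal L}(X_p,X_r')={\cal N}(X_p,X_r')$.
\item[(d)] If $p\ne r$, no infinite dimensional Banach space embeds isomorphically into both $X_p$ and $X_r$.
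\end{itemize}
\end{theorem}

\begin{pf}
The first assertion is part of prop.\ 4.1. Write $X=X_p$.

(a) Let $u\in{\cal L}(\ell_2^m,X)$. Theorem 4.1, applied to the span of $r_1,\dots,r_m$, gives a function $\Phi$ with
\begin{equation}\label{rad}
ue_i=\E(r_i\Phi),\qquad\max\|\Phi\|\le C_2\|u\|.
\end{equation}
For $T\in{\cal L}(X,\ell_2)$, Bessel's inequality yields $\sum\|Tue_i\|^2\le\E\|T\Phi\|^2\le C_2^2\|T\|^2\|u\|^2$. Hence
\begin{equation}\label{hs}
{\bf P}_2(T)\le C_2\|T\|\qquad\mbox{for all }T\in{\cal L}(X,\ell_2).
\end{equation}
The same holds for $X'$. Indeed, for $u:\ell_2^m\to X'$ and $T:X'\to\ell_2$, the adjoint $u'T'$ factors through $X''=X$, so ${\bf P}_2(Tu)={\bf P}_2(u'T')\le C_2\|u\|\|T\|$.

Next we show that $X$ has cotype 2. Let $u\in{\cal L}(\ell_2^m,X)$ and $\sum\alpha_i^2=1$. Let $x_i'$ be norming functionals of the vectors $ue_i$. The operator $x\mapsto\sum\alpha_ix_i'(x)e_i$ is a contraction on $X$. By (\ref{hs}) it has an extension $T:Z\to\ell_2^m$ with ${\bf P}_2(T)\le C_2$. By lemma 3.1(iii), unit vectors $z_j\in Z$ supported on disjoint intervals satisfy $\sum|z'(z_j)|^{p'}\le\|z'\|^{p'}$ for all $z'\in Z'$. Since $p'>2$, it follows that
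\[
[T]_*\le{\bf P}_{p'}(T)\le{\bf P}_2(T)\le C_2.
\]
Prop.\ 4.3 now gives $\sum\alpha_i\|ue_i\|=\tr(Tu)\le C_1C_2\,\ell(u)$, as required.

For the dual, let $x_1',\dots,x_m'\in X'$ and $\sum\alpha_i^2=1$. Choose unit vectors $x_i\in X$ with $x_i'(x_i)=\|x_i'\|$, and apply (\ref{rad}) to the contraction $u:e_i\mapsto\alpha_ix_i$. Then
\[
\sum\alpha_i\|x_i'\|=\E\Big\langle\Phi,\sum r_ix_i'\Big\rangle\le C_2\,\E\Big\|\sum r_ix_i'\Big\|.
\]
So $X'$ has cotype 2. By (F2), (\ref{hs}) and its analogue for $X'$, both spaces are GT spaces.

(b) Let $z\in X_p\otimes X_r$. By (a) and (F1), the associated finite rank operator $X_p'\to X_r$ has ${\bf L}_2$-norm at most $c\,\varepsilon(z)$, where $c$ depends only on $p$ and $r$. The Hilbert space in a factorization can be taken finite dimensional, and $X_p$ is reflexive. Hence
\[
z=\sum_{i=1}^nue_i\otimes ve_i,\qquad u\in{\cal L}(\ell_2^n,X_p),\quad v\in{\cal L}(\ell_2^n,X_r),\quad\|u\|\|v\|\le2c\,\varepsilon(z).
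\]
Take $L_2(\Omega)=G_0\oplus G_1\oplus G_2$ as in (F3), and an orthonormal basis $h_1,\dots,h_{3n}$ which runs through bases of $G_0$, $G_1$ and $G_2$ in this order. Apply theorem 4.1 to the operator $G_0+G_1\to X_p$ which maps $h_i$ to $ue_i$ $(i\le n)$ and vanishes on $G_1$; call the resulting function $\Phi$. Apply it also to the operator $G_0+G_2\to X_r$ which maps $h_i$ to $ve_i$ $(i\le n)$ and vanishes on $G_2$; call the function $\Psi$. For $i>n$, one of the coefficients $\E(h_i\Phi)$ and $\E(h_i\Psi)$ is zero. By Parseval's identity,
\[
\E(\Phi\otimes\Psi)=\sum_{i=1}^{3n}\E(h_i\Phi)\otimes\E(h_i\Psi)=z.
\]
Therefore $\pi(z)\le\max\|\Phi\|\cdot\max\|\Psi\|\le2c\,C_2(p)C_2(r)\,\varepsilon(z)$.

(c) By (b),
\[
{\cal L}(X_p,X_r')=(X_p\otimes_\pi X_r)'=(X_p\otimes_\varepsilon X_r)'={\cal I}(X_p,X_r').
\]
Integral operators with values in a reflexive space are nuclear (Grothendieck; see \cite{du}, chapter VIII).

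(d) Let $(x_i)$ be a weakly null sequence in $X_p$ with $1\le\|x_i\|\le D$. After passing to a subsequence, there are disjoint intervals $I_i$ with $\|x_i-P_{I_i}x_i\|\le2^{-i}$. We claim that then
\begin{equation}\label{growth}
\frac{n^{1/p}}{2C_1}\le\E\Big\|\sum_{i=1}^ng_ix_i\Big\|\le Dn^{1/p}+1\qquad\mbox{for all }n.
\end{equation}
The upper estimate follows from lemma 3.1(ii). For the lower one, choose $z_i'=z_i'P_{I_i}$ of norm 1 with $z_i'(x_i)\ge\frac12$. Let $T$ be the operator of lemma 4.3(i) with $\lambda_i=1/n$, and let $ue_i:=x_i$. Then $\frac12n^{1-b}\le\tr(Tu)\le C_1\ell(u)$, and $1-b=1/p$.

The same proof gives (\ref{growth}) for every further subsequence. An infinite dimensional space which embeds into $X_p$ and $X_r$ is reflexive, so it contains a normalized weakly null sequence. Along a subsequence, the Gaussian averages would be of order $n^{1/p}$ and also of order $n^{1/r}$. Hence $p=r$.
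\end{pf}

Like Pisier's space, these reflexive spaces have only finite rank projections whose norms are of the largest possible order for projection constants.

\begin{cor}
There is $\delta_p>0$ such that every projection $R$ of finite rank $n$ on $X_p$ satisfies $\|R\|\ge\delta_p\sqrt n$.
\end{cor}

\begin{pf}
By (\ref{hs}) and (F1), $\sqrt n\le{\bf P}_2(R)\le C_2{\bf L}_2(R)\le cC_2\|R\|$.
\end{pf}

\section{Accessibility and conjugate operator ideals}

Let $({\cal A},{\bf A})$ be a maximal Banach ideal. For $M\in\FIN$ and $T\in{\cal L}(M,F)$ put
\[
\vec{\bf A}(T):=\inf\{{\bf A}(T:M\to N)\ :\ T(M)\subseteq N\in\FIN(F)\}.
\]
This is a norm on ${\cal L}(M,F)$, and $\|T\|\le{\bf A}(T)\le\vec{\bf A}(T)\le\dim M\cdot\|T\|$. The ideal is {\it right-accessible} if $\vec{\bf A}={\bf A}$ for all $M$ and $F$. An argument in the style of Pisier's (\cite{df}, 31.6) shows that this can fail, by an unbounded factor, for the inclusions into the reflexive space $X=X_p$.

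\begin{prop}
There is a maximal Banach ideal $({\cal B},{\bf B})$ such that ${\bf B}(J_M^X)\le1$ for all $M\in\FIN(X)$, while $\sup_M\vec{\bf B}(J_M^X)=\infty$.
\end{prop}

\begin{pf}
For $M,N\in\FIN$ and $T:M\to N$, let ${\bf B}(T)$ be the infimum of $\sum\|R_k\|\|S_k\|$ over all finite representations $T=\sum R_kS_k$ with $S_k:M\to X$ and $R_k:X\to N$. This ideal norm on FIN determines a maximal Banach ideal, and clearly ${\bf B}(id_X)\le1$.

Let $M\subseteq N\in\FIN(X)$ and $J_M^N=\sum R_kS_k$. Applying (F1) to the finite rank operators $J_N^XR_k$, we obtain ${\bf L}_2(J_M^X)\le c\sum\|R_k\|\|S_k\|$. Thus ${\bf L}_2(J_M^X)\le c\,\vec{\bf B}(J_M^X)$. The left side is unbounded in $M$, since $X$ is not isomorphic to a Hilbert space.
\end{pf}

The {\it conjugate ideal} ${\cal A}^\Delta$ consists of the operators $T$ for which
\[
{\bf A}^\Delta(T):=\sup\{|\tr(TL)|:L\mbox{ of finite rank},\ {\bf A}(L)\le1\}
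\]
is finite. Left-accessibility is defined like right-accessibility, for operators with values in a finite dimensional space and with finite dimensional quotients of the domain. In (\cite{oe96}, section 6), Oertel asked whether ${\cal A}^\Delta$ is left-accessible for every maximal Banach ideal, and whether the principle of local reflexivity always holds with ${\bf A}$ in place of the operator norm. He conjectured negative answers and restated the problem in \cite{oe07}. The following theorem determines exactly when the answers are positive. It does not depend on the preceding sections. Its proof uses an $\ell_1$-sum of finite dimensional spaces in the manner of Johnson \cite{joh}.

\begin{theorem}
For a maximal Banach ideal $({\cal A},{\bf A})$ the following statements are equivalent:
\begin{itemize}
\item[(a)] ${\cal A}$ is right-accessible.
\item[(b)] ${\cal A}^\Delta$ is left-accessible.
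\item[(c)] The principle of ${\cal A}$-local reflexivity holds, that is, ${\cal A}(M,F)''={\cal A}(M,F'')$ canonically and isometrically for all $M\in\FIN$ and all Banach spaces $F$.
\end{itemize}
\end{theorem}

\begin{pf}
The equivalence of (b) and (c) and the implication from (a) to (c) are due to Oertel (\cite{oe01}, theorems 3.2 and 3.4). Assume (c), and let $T\in{\cal L}(M,F)$ with ${\bf A}(T)\le1$. We have to show that $T$ belongs to
\[
C:=\{S\in{\cal L}(M,F):\vec{\bf A}(S)\le1\}.
\]
This set is convex and norm closed, hence weakly closed.

Let $E$ be the $\ell_1$-sum of all $N\in\FIN(F)$, let $i_N:N\to E$ be the canonical injections, and let $R:E\to F$ be the summation map. Fix an ultrafilter on $\FIN(F)$ which refines the order filter. Then $Uy:=\mbox{weak}^*\mbox{-}\lim_Ni_Ny$ defines a linear contraction $U:F\to E''$ with $R''U=j_F$.

By (c) and Goldstine's theorem there is a net $(S_\alpha)$ in ${\cal L}(M,E)$ with ${\bf A}(S_\alpha)\le1$ such that $S_\alpha x\to UTx$ weak$^*$ for all $x\in M$. Hence $RS_\alpha\to T$ weakly in ${\cal L}(M,F)$.

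If $P$ is the projection of $E$ onto finitely many summands, then $RPS_\alpha$ factors through the finite dimensional space $P(E)$, and so $RPS_\alpha\in C$. Since $M$ is finite dimensional, these operators converge to $RS_\alpha$ in norm. Thus $RS_\alpha\in C$ for all $\alpha$, and $T\in C$.
\end{pf}

\begin{cor}
Pisier's non-accessible ideal and the ideal ${\cal B}$ of prop.\ 6.1 are maximal Banach ideals which fail the principle of local reflexivity. Their conjugates are not left-accessible.\hfill$\Box$
\end{cor}

\section{Questions and open problems}

\begin{itemize}
\item Are $\varepsilon$ and $\pi$ also equivalent on $X_p'\otimes X_p'$?
\item Pisier's construction can start from any space of cotype 2. Which separable reflexive spaces embed into a reflexive $X$ such that $X$ and $X'$ are GT spaces of cotype 2? The space $\ell_2$ does not, since every operator from $X'$ to $\ell_2$ is compact.
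\item Is there an infinite dimensional reflexive GT space with the approximation property? The spaces $X_p$ fail this property: otherwise they would have the metric approximation property, and (F1) would make them Hilbertian.
\end{itemize}

\end{document}
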